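\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\fD{\mathfrak D}
\newcommand\fM{\mathfrak M}
\newcommand\iin{\mathrm{in}}
\newcommand\Hall{\mathrm{Hall}}
\newcommand\ii{\mathrm{i}}
\newcommand\D{\mathrm D}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
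\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\CT{CT}
\DeclareMathOperator\Rea{Re}
\DeclareMathOperator\Ima{Im}

\title{Scattering diagrams and stability conditions on $\PP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bousseau proved that the intersection Hodge numbers of moduli spaces of Bridgeland semistable objects on $\PP^2$ are computed by a scattering diagram whose initial rays are the line bundles. We extend this theorem to $\PP^n$ for every $n$. The diagram lives on the space of real-rooted polynomials of degree $n$ and takes values in the motivic Hall algebra. Each of its coefficients is obtained from the line bundles by a finite algorithm.

For $\PP^3$, the same algorithm runs in an explicit algebra and expresses the $K$-theoretic Donaldson--Thomas invariants of Bridgeland moduli spaces as constant terms of rational functions. We also prove that the Hodge-theoretic form of the theorem fails for all $n\geq 3$, and the $K$-theoretic form for all $n\geq 4$.
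\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Scattering diagrams record how counts of semistable objects change with the stability condition \cite{KS14,Bri17}. Such a diagram becomes a tool for computation once its initial walls are known. Bousseau \cite[Theorem 0.1]{Bou22} found them for the projective plane. He showed that the diagram $\fD^{\PP^2}_{u,v}$, built from the intersection Hodge polynomials of the moduli spaces of semistable objects in $\D^b(\PP^2)$, is the consistent completion $S(\fD^\iin_{u,v})$ of the rays attached to $\cO(k)$ and $\cO(k)[1]$.

In this paper we remove the restriction on the dimension. We work over $\C$ and fix $n\geq 2$. Let $U$ be the space of monic real polynomials of degree $n$ with distinct real roots:
\[ p=(x-t_1)\cdots(x-t_n),\qquad t_1<\dots<t_n .\]
Every $p\in U$ determines a category $\cS_p\subset \D^b(\PP^n)$ of Bridgeland semistable objects of a fixed phase. Its moduli stacks $\fM_p(\gamma)$ are indexed by $\gamma\in\Gamma=K_0(\PP^n)$. We measure these stacks in three algebras:
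\begin{itemize}
\item[(i)] the motivic Hall algebra $A_\Hall$, through their motivic classes;
\item[(ii)] an explicit algebra $A_K$, through virtual Euler characteristics of tautological classes;
\item[(iii)] the quantum torus $A_{u,v}$, through virtual Hodge polynomials.
\end{itemize}
For each choice $A_\bullet$, the stacks $\fM_p(\gamma)$ give a scattering diagram $\fD^{\PP^n}_\bullet$ on $U$ (in case (ii), for $n\leq3$). The shifts of line bundles give an initial diagram $\fD^\iin_\bullet$.

\begin{thm}[=Theorem \ref{thm_main}]\label{thm_intro}
In each of the three cases
\[ A_\Hall \text{ and } n \text{ arbitrary},\qquad A_K \text{ and } n\leq 3,\qquad A_{u,v}\text{ and } n=2,\]
the initial diagram has a unique consistent completion $S(\fD^\iin_\bullet)$, and
\[ \fD^{\PP^n}_\bullet=S(\fD^\iin_\bullet).\]
The coefficient of class $\gamma$ at $p$ is a noncommutative integral polynomial in the initial coefficients attached to the $\cO(k)$ with $t_1\leq k\leq t_n$. This polynomial is computed by a finite algorithm and does not depend on the algebra.
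\end{thm}

The third case is Bousseau's theorem. The bounds on $n$ in the second and third cases are optimal.

\begin{thm}[=Theorem \ref{thm_sharp}]\label{thm_sharp_intro}
The diagram $\fD^\iin_{u,v}$ has no consistent completion if $n\geq 3$. The diagram $\fD^\iin_K$ has no consistent completion if $n\geq 4$.
\end{thm}

For $n\geq4$, Theorem \ref{thm_intro} is thus an identity in the Hall algebra, and we do not extract numerical invariants from it.

\subsection{Description of the scattering diagrams}

A class $\gamma\in\Gamma$ is a linear form on polynomials of degree at most $n$, with $[\cO(k)]$ acting by evaluation at $k$. The walls of class $\gamma$ lie in the hyperplane $\gamma(p)=0$. For $\gamma=[\cO(k)]$, this hyperplane meets $U$ in the $n$ components $\{t_j=k\}$. They are the initial walls, and the $j$-th one carries $\cO(k)[n-j]$. For $n=2$, the space $U$ is the outside of a parabola and these are Bousseau's tangent half-lines.

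A wall of class $\gamma$ is only allowed where the $n$ inequalities
\begin{equation}\label{eq_cone_intro}
\gamma\big(p/(x-t_j)\big)\geq 0
\end{equation}
hold. For $n=2$ they amount to Bogomolov's inequality, and outgoing rays satisfy them automatically. For $n\geq3$ this is no longer true. A wall can be created at one place and disappear at another, and a completion exists only if the initial coefficients satisfy relations. The existence of $S(\fD^\iin_\bullet)$ is therefore part of Theorem \ref{thm_intro}, and our proof of it is geometric.

\subsection{Structure of the proof of the main result}

Uniqueness is proved in the surface obtained by translating and rescaling the roots of a given polynomial. In this surface, the inequalities \eqref{eq_cone_intro} confine the ancestors of a wall to a compact triangle and provide a quantity on which to induct.

Consistency comes from Harder--Narasimhan filtrations. The numerical versions also use that $\Ext^m$ vanishes on $\cS_p$ for $m\geq n$.

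The initial data are found by Serre duality. If all the roots of $p$ lie in $(k-1,k+1)$, then $\cS_p$ is orthogonal to $\cO(k+1),\dots,\cO(k+n)$, and so its objects are built from $\cO(k)$.

\subsection{Applications to Donaldson--Thomas invariants of $\PP^3$}

Given a sequence $\underline\alpha=(\alpha_1,\dots,\alpha_l)$ of classes $\pm[\cO(k)]$ and a tautological class $F$ (see \S\ref{sec_algebras}), put
\begin{equation}\label{eq_CT}
I_{\underline\alpha}(F)=\CT\Big[F\Big(\sum_a z_a\alpha_a\Big)\prod_{a<b}\Big(1-\frac{z_a}{z_b}\Big)^{\chi(\alpha_a,\alpha_b)}\Big(1-\frac{z_b}{z_a}\Big)^{\chi(\alpha_b,\alpha_a)}\Big].
\end{equation}
Here $\CT$ is the constant term of the expansion in the region $|z_1|\gg\dots\gg|z_l|$.

\begin{cor}[=Corollary \ref{cor_DT}]
Let $n\leq3$. For every $p$ and $\gamma\neq0$, the scattering algorithm gives finitely many rational numbers $c_{\underline\alpha}$ such that, for all tautological classes $F$,
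\[ \chi\big(\fM_p(\gamma),F\big)=\sum_{\underline\alpha}c_{\underline\alpha}\,I_{\underline\alpha}(F).\]
\end{cor}

There is no assumption on the rank of $\gamma$, and strictly semistable objects are allowed.

\subsection{Relations with previous works}

\subsubsection{Surfaces}
The division of the proof into consistency, initial data and uniqueness is Bousseau's \cite{Bou22}. His diagram has been extended to other phases and to the physical central charge of local $\PP^2$ in \cite{BDLP}, and its geometry is studied in \cite{GR}. Other surfaces are considered in \cite{Moz,LPR}. Phases of line bundles are used to find empty regions on del Pezzo surfaces in \cite{Zha}. We know of no earlier determination of the stability scattering diagram of $\PP^n$ for $n\geq3$.

\subsubsection{Kontsevich--Soibelman and Bridgeland}
Our scattering diagrams are wall-crossing structures in the sense of \cite{KS14}, with prescribed support. Hall algebra scattering diagrams were introduced for quivers in \cite{Bri17}; see \cite{GX} for derived Hall algebras.

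\subsubsection{Li}
The use of real-rooted polynomials as stability parameters is due to C.~Li \cite{Li25}. He predicted the family of stability conditions in Proposition \ref{prop_family}, which for $n=3$ comes from \cite{Mac14,BMS16}. The dependence on the real part alone, the inequalities \eqref{eq_cone_intro} and the monotonicity in \S\ref{sec_Sp} are also ideas from \cite{Li25}. A two-parameter subfamily was constructed for all $n$ in \cite{Li26,LLL}. We need the whole family as a tool, and \S\ref{sec_family} deduces it from this subfamily.

\subsubsection{Karpov--Moreira}
The algebra $A_K$ is a tautological version of the $K$-Hall algebra of Karpov and Moreira \cite{KM}. Deducing wall-crossing in this algebra from Halpern-Leistner's localization theorem is their idea. Karpov \cite{Kar} used it to express the positive-rank invariants of certain Fano threefolds, including $\PP^3$, through the invariants of two-dimensional sheaves. Our reduction ends at line bundles, for which there is nothing left to compute.

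\subsection{Plan of the paper}
Section \ref{sec_algebraic} contains the algebraic side and the algorithm. Section \ref{sec_geometric} constructs $\fD^{\PP^n}_\bullet$. Its consistency is proved in \S\ref{sec_consistency}, and its initial data are found in \S\ref{sec_initial}. Theorems \ref{thm_intro} and \ref{thm_sharp_intro} are proved in \S\ref{sec_main}. Section \ref{sec_applications} treats $\PP^2$ and $\PP^3$.

\section{The scattering diagram $S(\fD^\iin)$}\label{sec_algebraic}

We define scattering diagrams in \S\ref{sec_diagrams}. In \S\ref{sec_completion} we show that a consistent diagram is computed from its initial data. The three coefficient algebras are introduced in \S\ref{sec_algebras}.

\subsection{Scattering diagrams}\label{sec_diagrams}

Let $H$ be the hyperplane class. We identify $\Gamma\otimes\R$ with the dual of $\R[x]_{\leq n}$ by
\[ \gamma(x^m)=m!\,H^{n-m}\ch_m(\gamma),\qquad\text{so that}\quad [\cO(k)](f)=f(k).\]
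We write $\gamma^\perp=\{p\in U\mid\gamma(p)=0\}$. For $p\in U$ with roots $t_1<\dots<t_n$, put $p_j=p/(x-t_j)$ and
\[ \Gamma_p=\{\gamma\in\Gamma\setminus\{0\}\mid \gamma(p)=0,\ \gamma(p_j)\geq0\text{ for all }j\},\qquad \varphi_p(\gamma)=\gamma(p')=\sum_j\gamma(p_j).\]
The polynomials $p,p_1,\dots,p_n$ form a basis of $\R[x]_{\leq n}$ which depends continuously on $p$. Hence $\varphi_p>0$ on $\Gamma_p$. Moreover, when $p$ ranges over a compact set, only finitely many $\gamma$ satisfy $\gamma\in\Gamma_p$ and $\varphi_p(\gamma)\leq M$ for a given $M$.

We write $\alpha<_p\gamma$ if $\alpha$ and $\gamma-\alpha$ both lie in $\Gamma_p$, and $\alpha\leq_p\gamma$ if $\alpha<_p\gamma$ or $\alpha=\gamma$. For a given $\gamma$ there are finitely many such $\alpha$.

Let $A=\bigoplus_{\gamma\in\Gamma}A_\gamma$ be a graded associative ring with unit. Let $G_p$ be the group of formal sums
\[ g=1+\sum_{\gamma\in\Gamma_p}g(\gamma),\qquad g(\gamma)\in A_\gamma.\]
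We set $g(\gamma)=0$ for the other nonzero classes. Given $q\in U$, each $g\in G_p$ has a unique factorization $g=g_+g_0g_-$ in $G_p$ whose factors involve only classes with $\gamma(q)>0$, $\gamma(q)=0$ and $\gamma(q)<0$ respectively. Indeed, one solves for the coefficients by induction on $\varphi_p$. We put $\Pi_q(g)=g_0$. For $\gamma\in\Gamma_p$ with $\gamma(q)=0$, the same induction gives
\begin{equation}\label{eq_B}
\Pi_q(g)(\gamma)=g(\gamma)+B_{p,q,\gamma}(g),
\end{equation}
where $B_{p,q,\gamma}(g)$ is a noncommutative integral polynomial in the $g(\alpha)$ with $\alpha<_p\gamma$. It depends on $q$ only through the signs of the numbers $\alpha(q)$, and it is zero if they all vanish.

\begin{defn}\label{def_diagram}
A \emph{scattering diagram} with values in $A$ is a family of elements $g_p\in G_p$, for $p\in U$. It is \emph{consistent} if, for all $p\in U$ and $\gamma\in\Gamma_p$, we have
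\[ g_q(\gamma)=\Pi_q(g_p)(\gamma)\quad\text{for all }q\in\gamma^\perp\text{ close enough to }p.\]
\end{defn}

At a general point of a wall, $g_p$ is the usual wall-crossing element. Where several walls meet, consistency says that the ordered products of the wall-crossing elements along short transversal paths on the different sides of $p$ all equal $g_p$.

\subsection{Consistent completions}\label{sec_completion}

For $k\in\Z$ and $1\leq j\leq n$, put
\[ W_{k,j}=\{p\in U\mid t_j=k\},\qquad \gamma_{k,j}=(-1)^{n-j}[\cO(k)].\]
The hypersurface $W_{k,j}$ is connected. For $p\in W_{k,j}$ we have $\gamma_{k,j}(p_j)>0$, and $\gamma_{k,j}(p_l)=0$ for $l\neq j$. So $\gamma_{k,j}$ is a primitive vector on an extremal ray of $\Gamma_p$, and
\begin{equation}\label{eq_minimal}
\text{there is no }\alpha\text{ with }\alpha<_p\gamma_{k,j}.
\end{equation}

The \emph{initial region} is
\[ U^\iin=\bigcup_{k\in\Z}\{p\in U\mid k-1<t_1,\ t_n<k+1\}.\]
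It contains every $p$ with $t_n-t_1<1$. A polynomial in $U^\iin$ has at most one integer root.

\begin{defn}
An \emph{initial diagram} $\fD^\iin$ is a choice of elements $e_{k,j}(m)\in A_{m\gamma_{k,j}}$ for all $k$, $j$ and $m\geq1$. A \emph{consistent completion} of $\fD^\iin$ is a consistent scattering diagram such that, for $p\in U^\iin$,
\[ g_p=1+\sum_{m\geq1}e_{k,j}(m)\ \text{ if }p\in W_{k,j},\qquad g_p=1\ \text{ if $p$ has no integer root.}\]
\end{defn}

\begin{prop}\label{prop_unique}
For $p\in U$ and $\gamma\in\Gamma_p$, there is a noncommutative integral polynomial $P_{p,\gamma}$ in variables $e_{k,j}(m)$, with $t_1\leq k\leq t_n$, which has the following property. For every $A$ and every consistent completion of an initial diagram, $g_p(\gamma)$ is the value of $P_{p,\gamma}$ on the initial coefficients.
\end{prop}

In particular there is at most one consistent completion. We denote it by $S(\fD^\iin)$ when it exists.

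The proof takes place in a surface. Fix $0=\xi_1<\dots<\xi_n=1$, and let $\Sigma\subset U$ be the set of polynomials
\[ q=\prod_j(x-b-s\xi_j),\qquad b\in\R,\ s>0.\]
Put $\delta=\min_j(\xi_{j+1}-\xi_j)$, fix an integer $N>n^2/\delta$, and set $\Psi(q,\gamma)=s^N\varphi_q(\gamma)$.

\begin{lem}\label{lem_ray}
Near a point $q\in\Sigma$ with $\gamma\in\Gamma_q$, the set $\gamma^\perp\cap\Sigma$ is the graph of a smooth function $b(s)$. Along an arc of this graph on which $\gamma\in\Gamma_q$, the function $b$ is nonincreasing in $s$, the function $b+s$ is nondecreasing, and $\Psi(q,\gamma)$ is strictly increasing.
\end{lem}

\begin{proof}
Put $a_j=\gamma(q_j)\geq0$ and $\varphi=\sum a_j>0$. We have $\partial_b\gamma(q)=-\varphi$ and $\partial_s\gamma(q)=-\sum\xi_ja_j$. So the set is a graph, and $db/ds=-\bar\xi$, where $\bar\xi=\sum\xi_ja_j/\varphi\in[0,1]$. This gives the claims on $b$ and $b+s$.

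The $l$-th root moves with velocity $\xi_l-\bar\xi\in[-1,1]$. For $l\neq j$, the quotient of $q_j$ by its factor $x-b-s\xi_l$ is $(q_j-q_l)/\big(s(\xi_j-\xi_l)\big)$. Therefore
\[ \Big|\frac{d\varphi}{ds}\Big|=\Big|\sum_{j\neq l}(\xi_l-\bar\xi)\,\frac{a_j-a_l}{s(\xi_j-\xi_l)}\Big|\leq\frac{n^2}{\delta s}\,\varphi<\frac Ns\,\varphi,\]
and $s^N\varphi$ is strictly increasing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_unique}]
Write $\gamma_0$ for the given class. We may assume that $p\notin U^\iin$. Choose the $\xi_j$ so that $p\in\Sigma$, and consider the compact triangle
\[ T=\{q\in\Sigma\mid t_1\leq b,\ b+s\leq t_n,\ s\geq\tfrac12\},\]
whose top vertex is $p$. For $\gamma\in\Gamma$, put
\[ T_\gamma=\{q\in T\mid\gamma\in\Gamma_q,\ \Psi(q,\gamma)\leq\Psi(p,\gamma_0)\}.\]
The set $\Lambda$ of classes with $T_\gamma\neq\emptyset$ is finite. If $q\in T_\gamma$ and $\alpha<_q\gamma$, then $\Psi(q,\alpha)<\Psi(q,\gamma)$, so $q\in T_\alpha$ and $\alpha\in\Lambda$.

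Each $T_\gamma$ is compact and semialgebraic, and it is locally contained in a graph by Lemma \ref{lem_ray}. So there is a finite set $\cV\subset T$, containing $p$, such that for all $\gamma\in\Lambda$:
\begin{itemize}
\item[(i)] each component of $T_\gamma\setminus\cV$ is a graph over an open interval of values of $s$, with both endpoints in $\cV$;
\item[(ii)] on each component, every function $q\mapsto\alpha(q)$ with $\alpha\in\Lambda$ is everywhere positive, everywhere negative, or identically zero.
\end{itemize}
We call these components the edges of $T_\gamma$.

The coefficient $g_q(\gamma)$ is constant along each edge of $T_\gamma$. Indeed, if $q_0$ is on the edge and $\alpha<_{q_0}\gamma$, then $\alpha$ lies in $\Lambda$ and vanishes at $q_0$, so it vanishes on the whole edge. Thus $B_{q_0,q,\gamma}=0$ for $q$ on the edge, and consistency shows that $g_q(\gamma)$ is locally constant.

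We now compute $g_w(\gamma)$ for the finitely many pairs $(w,\gamma)$ with $w\in\cV\cap T_\gamma$, by induction on $\Psi(w,\gamma)$. If $w\in U^\iin$, then $g_w(\gamma)$ is zero or some $e_{k,j}(m)$, where $k$ is a root of $w$ and so lies in $[t_1,t_n]$.

Otherwise $s\geq1$ at $w$. Consider the points $q$ of $\gamma^\perp\cap\Sigma$ just below $w$, that is, close to $w$ and with a smaller value of $s$. By semialgebraicity, the signs of the numbers $\gamma(q_j)$ and $\alpha(q)$, for $\alpha\in\Lambda$, are the same for all of them. If $\gamma\notin\Gamma_q$, then $g_q(\gamma)=0$, and consistency at $w$ gives
\begin{equation}\label{eq_rec1}
g_w(\gamma)=-B_{w,q,\gamma}(g_w).
\end{equation}
If $\gamma\in\Gamma_q$, then Lemma \ref{lem_ray} shows that $q\in T_\gamma$. So $q$ lies on an edge with upper endpoint $w$. Let $w'$ be its lower endpoint. Consistency at $w$ and at $w'$ gives
\begin{equation}\label{eq_rec2}
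g_w(\gamma)=g_{w'}(\gamma)+B_{w',q,\gamma}(g_{w'})-B_{w,q,\gamma}(g_w).
\end{equation}
By Lemma \ref{lem_ray}, $\Psi(w',\gamma)<\Psi(w,\gamma)$. So the right-hand sides of \eqref{eq_rec1} and \eqref{eq_rec2} only involve pairs with a smaller value of $\Psi$. None of the choices depends on $A$ or on the diagram.
\end{proof}

We call the recursion \eqref{eq_rec1}--\eqref{eq_rec2} the \emph{scattering algorithm}. When $p$ has rational coefficients, finding $\Lambda$ and $\cV$ is a finite computation with real algebraic numbers.

\subsection{The initial diagrams $\fD^\iin_\Hall$, $\fD^\iin_K$ and $\fD^\iin_{u,v}$}\label{sec_algebras}

Let $\fM$ be the algebraic stack of objects of $\D^b(\PP^n)$ with no negative self-extensions. In each of the three algebras, $e_{k,j}(m)$ will measure the substack $BGL_m\subset\fM$ whose only point is $\cO(k)[n-j]^{\oplus m}$.

\subsubsection{The Hall algebra}
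Let $A_\Hall$ be the motivic Hall algebra of $\D^b(\PP^n)$ \cite[\S6.1]{KS08}, the motivic form of To\"en's derived Hall algebra \cite{Toe}. It is a $\Gamma$-graded associative ring in which every constructible substack of $\fM$ of finite type has a class. Suppose that two such substacks parametrize objects of the heart of one $t$-structure. Then their product is the class, over $\fM$, of the stack of short exact sequences with subobject in the first and quotient in the second. We let $e_{k,j}(m)$ be the class of $BGL_m\subset\fM$.

\subsubsection{The quantum torus}
Let $A_{u,v}=\bigoplus_\gamma\Q(u,v)z^\gamma$, with
\[ z^\alpha z^\beta=(uv)^{-\chi(\beta,\alpha)}z^{\alpha+\beta},\qquad e_{k,j}(m)=z^{m\gamma_{k,j}}\prod_{a=0}^{m-1}\big((uv)^m-(uv)^a\big)^{-1}.\]

\subsubsection{The $K$-theoretic algebra}
The linear forms $r_k(\gamma)=\chi(\gamma\otimes\cO(k))$, for $0\leq k\leq n$, are coordinates on $\Gamma$. Define integers $c_{kl}$ by $\chi(\alpha,\beta)=\sum c_{kl}r_k(\alpha)r_l(\beta)$. The ring of \emph{tautological classes} is
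\[ R=\Q[\psi_{m,k},\lambda_k^{\pm1}\mid 0\leq k\leq n,\ m\in\Z\setminus\{0\}].\]
A family $\cE$ of objects of $\D^b(\PP^n)$ gives perfect complexes $V_k=R\Gamma(\PP^n,\cE(k))$ on its base. For $F\in R$, we define a rational $K$-theory class $F(\cE)$ by substituting the Adams operation $\psi^m(V_k)$ for $\psi_{m,k}$, and $\det V_k$ for $\lambda_k$. Here $\psi^{-m}(V)=\psi^m(V^\vee)$. In the same way, $F(\sum z_a\alpha_a)$ is defined by
\[ \psi_{m,k}\mapsto\sum_a r_k(\alpha_a)z_a^m,\qquad\lambda_k\mapsto\prod_a z_a^{r_k(\alpha_a)}.\]
The direct sum of families corresponds to the coproduct $\Delta$ on $R$ for which the $\psi_{m,k}$ are primitive and the $\lambda_k$ are grouplike.

Give $\psi_{m,k}$ the \emph{$\gamma$-weight} $m$, and $\lambda_k$ the $\gamma$-weight $r_k(\gamma)$. Let $(A_K)_\gamma$ be the space of linear forms on $R$ which vanish on all monomials of nonzero $\gamma$-weight. For $f\in(A_K)_\alpha$ and $g\in(A_K)_\beta$, put
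\[ (fg)(F)=(f\otimes g)\big(\Delta(F)\,\Theta_{\alpha,\beta}\big),\]
where
\[ \Theta_{\alpha,\beta}=(-1)^{\chi(\alpha,\beta)}\prod_{k,l}\big(\lambda_k^{r_l(\beta)}\otimes\lambda_l^{-r_k(\alpha)}\big)^{c_{kl}}\cdot\exp\Big(-\sum_{m\geq1}\sum_{k,l}\frac{c_{kl}+c_{lk}}{m}\,\psi_{-m,k}\otimes\psi_{m,l}\Big).\]
The series $\Theta_{\alpha,\beta}$ has total weight zero, and it has finitely many terms of each weight in the first factor. So $fg$ is a well-defined element of $(A_K)_{\alpha+\beta}$. The formula for $\Theta$ gives
\[ (\Delta\otimes1)\Theta_{\alpha+\beta,\gamma}=\Theta^{13}_{\alpha,\gamma}\Theta^{23}_{\beta,\gamma},\qquad(1\otimes\Delta)\Theta_{\alpha,\beta+\gamma}=\Theta^{12}_{\alpha,\beta}\Theta^{13}_{\alpha,\gamma}.\]
Hence the product is associative, and an $l$-fold product has kernel $\prod_{a<b}\Theta^{ab}$. The counit of $R$ is a unit.

The kernel has a geometric meaning. For families $\cE_1,\cE_2$ of classes $\alpha,\beta$, put $N_{ab}=\RHom(\cE_a,\cE_b)[1]$. The projective bundle formula gives $N_{ab}=-\sum c_{kl}V_k(\cE_a)^\vee V_l(\cE_b)$ in $K$-theory. Since $\Sym=\exp\sum_{m\geq1}\psi^m/m$, we obtain
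\begin{equation}\label{eq_theta}
\Theta_{\alpha,\beta}(\cE_1,\cE_2)=(-1)^{\rk N_{12}}\det(N_{12})\cdot\Sym(N_{12}\oplus N_{21}^\vee).
\end{equation}

We let $e_{k,j}(m)$ be the form $F\mapsto\chi(BGL_m,F(\cE))$, where $\cE$ is the universal object. For $\alpha=\pm[\cO(k)]$, let $e_\alpha\in(A_K)_\alpha$ be the form $F\mapsto\CT F(z\alpha)$. Evaluating the kernel gives, with the notation \eqref{eq_CT},
\begin{equation}\label{eq_word}
(e_{\alpha_1}\cdots e_{\alpha_l})(F)=I_{\underline\alpha}(F).
\end{equation}
When all the $\alpha_a$ are equal, the kernel is $\prod_{a\neq b}(1-z_a/z_b)$. So Weyl's integration formula gives
\begin{equation}\label{eq_weyl}
e_{k,j}(m)=e_{\gamma_{k,j}}^{\,m}/m!\,.
\end{equation}

\section{The scattering diagram $\fD^{\PP^n}$}\label{sec_geometric}

In \S\ref{sec_stab} we collect the results on stability conditions that we quote. In \S\ref{sec_family} we attach a stability condition to every monic polynomial with roots in the upper half-plane $\HH$. The categories $\cS_p$ are studied in \S\ref{sec_Sp}, and the diagrams are defined in \S\ref{sec_moduli}.

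\subsection{Stability conditions}\label{sec_stab}

Let $\Stab(\PP^n)$ be the space of stability conditions $\sigma=(Z,\cP)$ on $\D^b(\PP^n)$ with the support property. This property says that $|Z(E)|\geq c\|E\|$ for all semistable $E$, for some $c>0$ and a fixed norm on $\Gamma\otimes\R$. A \emph{lift} of a continuous family of central charges is a continuous family of stability conditions with these central charges. We use the following standard facts \cite{Bri07}, \cite[Appendix A]{BMS16}, \cite{Bay19}.

\begin{itemize}
\item[(S1)] The space $\Stab(\PP^n)$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. In particular, a lift over a connected space is determined by one value. The constant $c$ can be chosen uniformly on compact sets. For a fixed object, stability is an open condition and semistability is a closed condition.
\item[(S2)] Let $Q$ be a quadratic form which is nonnegative on the classes of $\sigma$-semistable objects and negative definite on $\ker Z$. Consider the set of central charges on whose kernel $Q$ is negative definite, and its component containing $Z$. Then an open neighbourhood of $\sigma$ is a covering space of this component.
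\item[(S3)] Given $\sigma$, $\phi\in\R$ and $M>0$, there is $\epsilon>0$ such that every $E\in\cP(\phi-\epsilon,\phi+\epsilon)$ with $|Z(E)|\leq M$ lies in $\cP(\phi)$.
\end{itemize}
The last fact holds because, for $\epsilon\leq\frac14$, the classes of the Harder--Narasimhan factors of $E$ lie in a fixed finite set. It implies that the set of $\sigma$ which have a semistable object of a given class is closed.

For $f\in\C[x]_{\leq n}$, define a central charge by $Z_f(\gamma)=-\gamma(f)$. For example,
\[ Z_{(x-\tau)^n}=-n!\int_{\PP^n}e^{-\tau H}\ch .\]

\begin{thm}[{\cite{Liu21}, \cite[\S\S5--6]{Li26}, \cite[\S\S4--6]{LLL}; see also \cite[\S2]{CF}}]\label{thm_li}
Let $C$ be an elliptic curve, and let $\pi\colon C^n\to\PP^n$ be the quotient by $\{\pm1\}^n\rtimes S_n$. The family $Z_{(x-\tau)^n}$, for $\tau\in\HH$, has a lift $\sigma_\tau$ such that:
\begin{itemize}
\item[(i)] $\sigma_\tau\otimes\cO(1)=\sigma_{\tau+1}$;
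\item[(ii)] there is a numerical stability condition $\tilde\sigma_\tau$ on $C^n$, with skyscraper sheaves of phase $1$, such that $E$ is $\sigma_\tau$-semistable of phase $\phi$ if and only if $\pi^*E$ is $\tilde\sigma_\tau$-semistable of phase $\phi$.
\end{itemize}
\end{thm}

\begin{lem}\label{lem_line_diag}
The line bundle $\cO(k)$ is $\sigma_\tau$-semistable of phase $1+\frac n\pi\arg(k-\tau)$, where the argument is taken in $(-\pi,0)$.
\end{lem}

\begin{proof}
On an abelian variety, skyscraper sheaves are stable for every numerical stability condition \cite[Theorem 1.1]{FLZ}. A line bundle is the image of a skyscraper sheaf under a derived equivalence, so it is stable too. Hence $\cO(k)$ is semistable.

Let $L$ be the pullback of $\cO(k)$ to $C^n$. The nonzero maps $L\to\cO_y$ and $\cO_y\to L[n]$ show that its phase lies in $[1-n,1]$. By continuity, the phase differs from $1+\frac n\pi\arg(k-\tau)$ by a constant. This expression takes every value in $(1-n,1)$, so the constant is zero.
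\end{proof}

\subsection{Polynomials with roots in the upper half-plane}\label{sec_family}

Let $\Omega=\HH^n/S_n$ be the space of monic polynomials of degree $n$ with all roots in $\HH$.

\begin{prop}\label{prop_family}
The family $Z_f$, for $f\in\Omega$, has a unique lift $\sigma_f=(Z_f,\cP_f)$ extending $\sigma_\tau$. It satisfies $\sigma_f\otimes\cO(1)=\sigma_{f(x-1)}$.
\end{prop}

The proof imitates the classical deduction of the Grace--Walsh--Szeg\H{o} theorem from Laguerre's theorem on polar derivatives \cite[Chapter 3]{RS}. We begin with a maximum principle.

\begin{lem}\label{lem_max}
Let $Z_w,Y_w\in\Hom(\Gamma,\C)$ depend polynomially on $w$, and let $\sigma_w$ be a lift of $Z_w$ over $|w|\leq1$. Suppose that $|Y_w(\gamma)|\leq|Z_w(\gamma)|$ for all $\gamma$ when $|w|=1$. Then $|Y_w(E)|\leq|Z_w(E)|$ whenever $|w|\leq1$ and $E$ is $\sigma_w$-semistable.
\end{lem}

\begin{proof}
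Fix $\epsilon>0$. On the pairs $(w,E)$ with $E$ $\sigma_w$-semistable, consider
\[ h(w,E)=|Y_w(E)|\,/\,|Z_w(E)|^{1+\epsilon}.\]
By (S1), there are positive constants with $|Z_w(E)|\geq c\|E\|\geq c_0$. So $h\to0$ as $\|E\|\to\infty$. Let $M$ be the supremum of $h$, which we may assume to be positive. Only finitely many classes have $h\geq M/2$, and by (S3) each of them is semistable on a compact set of $w$. So $M$ is attained, on a compact set of $w$. Choose a maximizing pair $(w_0,E)$ with $|w_0|$ as large as possible.

The object $E$ is stable. Otherwise its Jordan--H\"older factors $E_a$ would give
\[ |Y_{w_0}(E)|\leq M\sum_a|Z_{w_0}(E_a)|^{1+\epsilon}<M\Big(\sum_a|Z_{w_0}(E_a)|\Big)^{1+\epsilon}=M|Z_{w_0}(E)|^{1+\epsilon}.\]
So $E$ remains stable near $w_0$. If $|w_0|<1$, then $h(w,E)$ is the modulus of a holomorphic function near $w_0$ and has a local maximum there. It is then locally constant, against the choice of $w_0$. Thus $|w_0|=1$, and $M\leq c_0^{-\epsilon}$. The lemma follows by letting $\epsilon\to0$.
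\end{proof}

\begin{lem}\label{lem_laguerre}
Let $Z_\tau\in\Hom(\Gamma,\C)$ be polynomial in $\tau$ of degree at most $d$, where $d\geq1$, and suppose that it has a lift over $\HH$. Fix $\tau\in\HH$. Then the family
\[ Z_{\tau,\eta}=Z_\tau+\frac{\eta-\tau}{d}\,\partial_\tau Z_\tau,\qquad\eta\in\HH,\]
has a lift whose value at $\eta=\tau$ is the given stability condition $\sigma$ over $Z_\tau$.
\end{lem}

\begin{proof}
Let $E$ be $\sigma$-stable. We first show that $Z_{\tau,\eta}(E)\neq0$ for all $\eta\in\HH$. Suppose that it vanishes, so that $\eta\neq\tau$. Choose a closed round disc in $\HH$ with $\tau$ on its boundary and $\eta$ in its interior. Take an affine coordinate $w$ in which this is the unit disc, $\tau$ is the point $1$, and $\eta$ is a point $w_0$. The vanishing then reads
\[ \frac{\partial_wZ_w(E)}{Z_w(E)}\Big|_{w=1}=\frac d{1-w_0}.\]
Call this number $\kappa$. Since $|w_0|<1$, we have $\Rea\kappa>d/2$.

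On the other hand, $Y_w(\gamma)=w^d\,\overline{Z_{1/\bar w}(\gamma)}$ is polynomial in $w$, and it has the same modulus as $Z_w(\gamma)$ on the unit circle. As $E$ is stable near $w=1$, Lemma \ref{lem_max} gives
\[ s^d|Z_{1/s}(E)|\leq|Z_s(E)|\]
for real $s<1$ close to $1$. Equality holds at $s=1$. Comparing logarithmic derivatives there, we get $d-\Rea\kappa\geq\Rea\kappa$, which is a contradiction.

Now put $z=(\eta-\tau)/(\eta-\bar\tau)$, which ranges over the open unit disc, and $X=Z_{\tau,\bar\tau}$. Since $Z_{\tau,\eta}$ is affine in $\eta$,
\[ (1-z)Z_{\tau,\eta}=Z_\tau-zX.\]
The first step shows that $|X(E)|\leq|Z_\tau(E)|$ for stable $E$, and hence for semistable $E$. Fix $\rho<1$. By the support property, the form
\[ Q=|Z_\tau|^2-\rho^2|X|^2-\epsilon\|\cdot\|^2\]
is nonnegative on $\sigma$-semistable classes for small $\epsilon>0$. It is negative definite on the kernel of $Z_\tau-zX$ whenever $|z|\leq\rho$. So (S2) gives a lift over $|z|\leq\rho$. These lifts are compatible as $\rho\to1$.
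\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_family}]
For $0\leq m\leq n-1$, consider the family $Z_f$ with
\[ f=(x-\tau_1)\cdots(x-\tau_m)(x-\tau)^{n-m},\qquad(\tau_1,\dots,\tau_m,\tau)\in\HH^{m+1}.\]
We show by induction on $m$ that it has a lift extending $\sigma_\tau$. The case $m=0$ is Theorem \ref{thm_li}. For the induction step, fix $\tau_1,\dots,\tau_m$ and apply Lemma \ref{lem_laguerre} with $d=n-m$. It replaces $(x-\tau)^d$ by $(x-\eta)(x-\tau)^{d-1}$, which gives the next family.

The lift obtained in this way is continuous in all the variables. Indeed, it comes from a continuous lift by lifting the segments from $\tau$ to $\eta$. For a local homeomorphism from a Hausdorff space, lifts of paths depend continuously on parameters as soon as they all exist.

For $m=n-1$ we have a lift over $\HH^n$. By uniqueness of lifts it is $S_n$-invariant, so it descends to $\Omega$. The last assertion follows from uniqueness and Theorem \ref{thm_li}(i).
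\end{proof}

\subsection{The categories $\cS_p$}\label{sec_Sp}

By the Hermite--Biehler theorem \cite[Chapter 6]{RS}, the elements of $\Omega$ are exactly the polynomials
\begin{equation}\label{eq_HB}
f=p-\ii\sum_jc_jp_j,\qquad p\in U,\quad c_1,\dots,c_n>0.
\end{equation}
For such an $f$ we have $\Rea Z_f(\gamma)=-\gamma(p)$ and $\Ima Z_f(\gamma)=\sum c_j\gamma(p_j)$.

\begin{lem}\label{lem_real}
The categories $\cP_f(<\frac12)$, $\cP_f(\frac12)$ and $\cP_f(>\frac12)$ depend only on $p$.
\end{lem}

\begin{proof}
The set of possible $(c_j)$ is connected. So it is enough to compare two stability conditions $\sigma$ and $\sigma'$ with $\Rea Z=\Rea Z'$ whose slicings are at distance less than $\frac18$.

Let $E$ be $\sigma$-semistable of phase $\phi\leq\frac12$. Suppose that its first $\sigma'$-Harder--Narasimhan factor $E_1$ has phase $\phi'\geq\frac12$. Then $\phi>\frac38$, so $E_1$ and the cone of $E_1\to E$ lie in $\cP'(\frac14,\frac58)\subset\cP(0,1)$. Thus $E_1$ is a subobject of $E$ in the heart of $\sigma$, and $\arg Z(E_1)\leq\pi\phi$. But $\Rea Z(E_1)=\Rea Z'(E_1)\leq0$. This forces $\phi=\phi'=\frac12$.

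Hence $\cP(<\frac12)\subset\cP'(<\frac12)$ and $\cP(\leq\frac12)\subset\cP'(\leq\frac12)$. By symmetry these are equalities. Taking left orthogonals gives the equalities for $\geq\frac12$ and $>\frac12$.
\end{proof}

We denote these three categories by $\cS_p^-$, $\cS_p$ and $\cS_p^+$. The category $\cS_p$ is abelian of finite length.

\begin{cor}\label{cor_cone}
The class of every nonzero object of $\cS_p$ lies in $\Gamma_p$.
\end{cor}

\begin{proof}
Its class $\gamma$ satisfies $\gamma(p)=0$, and $\sum c_j\gamma(p_j)>0$ for all positive $c_j$.
\end{proof}

\begin{lem}\label{lem_monotone}
Let $b>0$ and $q=p(x+b)$. Then $\cS_p\subset\cS_q^+$ and $\cS_q\subset\cS_p^-$.
\end{lem}

\begin{proof}
Suppose first that $b$ is smaller than all the differences $t_{j+1}-t_j$. By Lagrange interpolation, $r=q-p$ equals $\sum c_jp_j$ with $c_j=p(t_j+b)/p'(t_j)>0$. For $s\in\R$, put $f_s=p+(s-\ii)r$. A root $x$ of $f_s$ satisfies
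\[ \sum_j\frac{c_j}{x-t_j}=-\frac{s+\ii}{s^2+1}.\]
The right-hand side has negative imaginary part, so $x\in\HH$. Hence $f_s\in\Omega$.

We have $Z_{f_s}=Z_{f_0}-s\Ima Z_{f_0}$. By uniqueness of lifts, $\sigma_{f_1}$ is obtained from $\sigma_{f_0}$ by a shear of $\C$. This shear preserves the heart and the semistable objects, and it strictly increases every phase in $(0,1)$. The real parts of $f_0$ and $f_1$ are $p$ and $q$. So $\cS_p$ and $\cS_p^+$ are contained in $\cS_q^+$, while $\cS_q$ and $\cS_q^-$ are contained in $\cS_p^-$. The general case follows by subdividing $b$.
\end{proof}

The same shears show that every category $\cP_f(\phi)$ with $\phi\notin\Z$ is a shift of some $\cS_p$. So fixing the phase $\frac12$ only discards the integral phases.

\begin{cor}\label{cor_ext}
For $E,E'\in\cS_p$, we have $\Ext^m(E,E')=0$ unless $0\leq m\leq n-1$.
\end{cor}

\begin{proof}
Negative extensions vanish in a heart. By Proposition \ref{prop_family} and Lemma \ref{lem_monotone}, the object $E(-n-1)$ lies in $\cS_{p(x+n+1)}\subset\cS_p^-$. So, for $m\geq n$, the Serre dual $\Hom(E',E(-n-1)[n-m])$ of $\Ext^m(E,E')$ is zero.
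\end{proof}

For $n=2$, this is the vanishing theorem of Li and Zhao \cite{LZ} used in \cite{Bou22}.

\subsection{Scattering diagrams from moduli stacks}\label{sec_moduli}

We quote the following result from \cite{LLL}; it rests on \cite{PT,BLM,AHH}. For every stability condition in the connected component of the $\sigma_\tau$, the semistable objects of a given class and phase form an open substack of $\fM$ of finite type, and this substack has a proper good moduli space. In particular, this holds for the stack $\fM_p(\gamma)$ of objects of $\cS_p$ of class $\gamma$.

The stack $\fM_p(\gamma)$ has a natural derived structure, with tangent complex $\RHom(\cE,\cE)[1]$, where $\cE$ is the universal object. By Corollary \ref{cor_ext}, it is smooth for $n=2$ and quasi-smooth for $n=3$. In these cases its structure sheaf has bounded coherent cohomology. As the good moduli space is proper, every perfect complex on the derived stack then has a finite Euler characteristic. For $F\in R$, we write $\chi(\fM_p(\gamma),F)$ for that of $F(\cE)$. It vanishes on monomials of nonzero $\gamma$-weight, since scalar automorphisms act on them with that weight.

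\begin{defn}
The scattering diagrams $\fD^{\PP^n}_\Hall$, $\fD^{\PP^n}_K$ (for $n\leq3$) and $\fD^{\PP^n}_{u,v}$ are given respectively by
\[ g_p(\gamma)=[\fM_p(\gamma)],\qquad g_p(\gamma)=\chi(\fM_p(\gamma),-),\qquad g_p(\gamma)=h(\fM_p(\gamma))\,z^\gamma,\]
where $h$ is the virtual Hodge polynomial, extended to stacks as a rational function.
\end{defn}

By Corollary \ref{cor_cone}, these are scattering diagrams in the sense of Definition \ref{def_diagram}.

\section{Consistency of $\fD^{\PP^n}$}\label{sec_consistency}

\subsection{Statement of Theorem \ref{thm_consistency}}

\begin{thm}\label{thm_consistency}
In each of the three cases of Theorem \ref{thm_intro}, the diagram $\fD^{\PP^n}_\bullet$ is consistent.
\end{thm}

For the proof, we fix $p\in U$ and $\gamma\in\Gamma_p$. In \S\ref{sec_local} we describe stability near $p$ inside the abelian category $\cS_p$. In \S\ref{sec_wcf} we deduce the required identity.

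\subsection{Local structure near a wall}\label{sec_local}

\begin{lem}\label{lem_local}
Let $q\in\gamma^\perp$ be close enough to $p$. An object $E$ of class $\gamma$ lies in $\cS_q$ if and only if it lies in $\cS_p$ and $[E'](q)\leq0$ for every subobject $E'\subset E$ in $\cS_p$.
\end{lem}

\begin{proof}
Let $\sigma=(Z,\cP)$ and $\sigma'=(Z',\cP')$ be the stability conditions attached to $p-\ii p'$ and $q-\ii p'$. The second polynomial lies in $\Omega$ when $q$ is close to $p$, and $\Ima Z=\Ima Z'$. By (S3), there is $\epsilon\in(0,\frac18)$ such that every object of $\cP(\frac12-2\epsilon,\frac12+2\epsilon)$ with $\Ima Z\leq\Ima Z(\gamma)$ lies in $\cS_p$. Take $q$ so close to $p$ that the two slicings are at distance less than $\epsilon$.

If $E\in\cS_q$, then $E\in\cS_p$ by the choice of $\epsilon$. The category $\cS_p$ is contained in the heart of $\sigma'$. So a subobject $E'$ of $E$ in $\cS_p$ is a subobject in that heart, and $[E'](q)=-\Rea Z'(E')\leq0$.

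Conversely, let $E\in\cS_p$. Its $\sigma'$-Harder--Narasimhan factors lie in $\cP(\frac12-2\epsilon,\frac12+2\epsilon)$ and have $\Ima Z\leq\Ima Z(\gamma)$. So they lie in $\cS_p$. We have $\Rea Z'(E)=0$. Hence, if $E\notin\cS_q$, its first factor $E'$ is a subobject in $\cS_p$ with $[E'](q)>0$.
\end{proof}

Taking $q$ in the rational affine subspace on which all the classes $\alpha\leq_p\gamma$ vanish, we see that every stack $\fM_p(\gamma)$ also occurs at a polynomial with rational coefficients.

\subsection{Wall-crossing formula}\label{sec_wcf}

Fix $q$ as in Lemma \ref{lem_local}. Choose a linear form $\theta\colon\Gamma\to\Q$ such that $\theta(\alpha)$ and $\alpha(q)$ have the same sign, possibly zero, for the finitely many $\alpha\leq_p\gamma$. Choose also a linear form $\kappa\colon\Gamma\to\Q$ which is positive on $\Gamma_p$. The slope $\mu=\theta/\kappa$ gives Harder--Narasimhan filtrations in the finite length category $\cS_p$.

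For $\alpha\leq_p\gamma$, these filtrations define a $\Theta$-stratification of $\fM_p(\alpha)$. Indeed, on a finite type stack in characteristic zero with affine diagonal and a good moduli space, a rational line bundle and a norm on graded points define such a stratification \cite[\S\S5--6]{HL14}. Here, a filtration of a point is a filtration in $\cS_p$, with factors of classes $\alpha_a$ and with decreasing weights $w_a$. We use a rational combination of the $\det V_k$ and the norm given by $\kappa$, so that the numerical invariant is
\[ \frac{\sum_aw_a\big(\theta(\alpha_a)-\mu(\alpha)\kappa(\alpha_a)\big)}{\big(\sum_aw_a^2\kappa(\alpha_a)\big)^{1/2}}.\]
For an unstable object, it is maximized by the Harder--Narasimhan filtration.

Let $\fM^\mu(\alpha)\subset\fM_p(\alpha)$ be the open substack of $\mu$-semistable objects. Its good moduli space is projective over that of $\fM_p(\alpha)$, by the same result. So it defines an element $g^\mu(\alpha)\in A_\bullet$, in the same way as $\fM_p(\alpha)$ defines $g_p(\alpha)$. The stratum of type $(\alpha_1,\dots,\alpha_l)$ has centre $\prod_a\fM^\mu(\alpha_a)$.

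\begin{prop}\label{prop_wcf}
In each of the three cases, and for every $\alpha\leq_p\gamma$,
\[ g_p(\alpha)=\sum_{\substack{\alpha_1+\dots+\alpha_l=\alpha,\ \alpha_a\in\Gamma_p\\ \mu(\alpha_1)>\dots>\mu(\alpha_l)}}g^\mu(\alpha_1)\cdots g^\mu(\alpha_l).\]
\end{prop}

\begin{proof}
In $A_\Hall$, each product is the class of the corresponding stratum, because Harder--Narasimhan filtrations are unique. The strata partition $\fM_p(\alpha)$, so the formula follows.

For $A_{u,v}$ and $n=2$, Corollary \ref{cor_ext} gives $\dim\Ext^1(E_2,E_1)-\dim\Hom(E_2,E_1)=-\chi(E_2,E_1)$ on $\cS_p$. So the stack of extensions of $E_2$ by $E_1$ has virtual Hodge polynomial $(uv)^{-\chi(E_2,E_1)}$. By induction on $l$, the stratum has virtual Hodge polynomial
\[ (uv)^{-\sum_{a<b}\chi(\alpha_b,\alpha_a)}\prod_ah(\fM^\mu(\alpha_a)).\]
This is the coefficient of $z^\alpha$ in the product.

For $A_K$ and $n\leq3$, we argue as in \cite{KM}. We use the virtual non-abelian localization theorem \cite{HL15,HL20}. Let $\mathfrak X$ be a quasi-smooth derived stack of finite type with affine diagonal. Suppose that it has a $\Theta$-stratification whose centres $\mathfrak Z$, including the semistable locus, have proper good moduli spaces. Then, for every perfect complex $\mathcal F$,
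\[ \chi(\mathfrak X,\mathcal F)=\sum_{\mathfrak Z}\chi\Big(\mathfrak Z,\ \mathcal F\otimes\Sym(N\oplus T^\vee)\otimes\det(N)[-\rk N]\Big).\]
Here $N$ is the normal complex of the stratum, and $T$ is the tangent complex of the stratum relative to its centre. For reasons of weight, only finitely many symmetric powers contribute.

The stack $\mathfrak X=\fM_p(\alpha)$ is quasi-smooth by Corollary \ref{cor_ext}. On the centre $\prod_a\fM^\mu(\alpha_a)$, the universal object is $\bigoplus_a\cE_a$, and
\[ N=\bigoplus_{a<b}N_{ab},\qquad T=\bigoplus_{a<b}N_{ba}.\]
Take $\mathcal F=F(\cE)$. By \eqref{eq_theta}, the contribution of this centre is $\big(g^\mu(\alpha_1)\cdots g^\mu(\alpha_l)\big)(F)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm_consistency}}

In Proposition \ref{prop_wcf}, group the factors of positive, zero and negative slope. This gives the factorization $g_p=g_+g_0g_-$ of \S\ref{sec_diagrams} in all degrees $\alpha\leq_p\gamma$, with $g_0(\alpha)=g^\mu(\alpha)$ when $\alpha(q)=0$. Hence $\Pi_q(g_p)(\gamma)=g^\mu(\gamma)$. By Lemma \ref{lem_local}, the open substacks $\fM^\mu(\gamma)$ and $\fM_q(\gamma)$ of $\fM$ are equal. So $\Pi_q(g_p)(\gamma)=g_q(\gamma)$. \qed

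\section{Initial data for $\fD^{\PP^n}$}\label{sec_initial}

We first locate the line bundles with respect to $\cS_p$, and then determine $\cS_p$ on the initial region.

\begin{lem}\label{lem_line}
The object $\cO(k)[n-j]$ lies in $\cS_p^+$ if $k>t_j$, in $\cS_p$ if $k=t_j$, and in $\cS_p^-$ if $k<t_j$.
\end{lem}

\begin{proof}
Let $W\subset W_{k,j}$ be the set of $p$ such that $\cO(k)[n-j]\in\cS_p$. We use the continuous family $\sigma_{p-\ii p'}$. The set $W$ is closed, since semistability is a closed condition. At a point of $W$ the object is stable, by Corollary \ref{cor_cone} and \eqref{eq_minimal}. Its central charge is purely imaginary along $W_{k,j}$, so $W$ is also open in $W_{k,j}$.

For $\tau\in\HH$, the $j$-th root of the real part of $(x-\tau)^n$ is the real number $t$ with
\[ n\arg(t-\tau)=-\pi\big(n-j+\tfrac12\big).\]
Choose $\tau$ so that this root is $k$. By Lemma \ref{lem_line_diag}, the object $\cO(k)[n-j]$ is then $\sigma_\tau$-semistable of phase $\frac12$. So $W$ is not empty, and $W=W_{k,j}$ by connectedness.

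The two other cases follow from Lemma \ref{lem_monotone}, by translating $p$ until its $j$-th root is $k$.
\end{proof}

\begin{thm}\label{thm_initial}
Suppose that $k-1<t_1$ and $t_n<k+1$. If $t_j=k$, then the objects of $\cS_p$ are the direct sums of copies of $\cO(k)[n-j]$. If $k$ is not a root of $p$, then $\cS_p=0$.
\end{thm}

\begin{proof}
Let $E\in\cS_p$ and $k+1\leq l\leq k+n$. Since $l>t_n$, Lemma \ref{lem_line} gives $\cO(l)\in\cS_p^+$. So
\[ \Hom(\cO(l),E[m])=0\qquad\text{for }m\leq0.\]
Since $l-n-1<t_1$, it also gives $\cO(l-n-1)[n-1]\in\cS_p^-$. So, by Serre duality,
\[ \Hom(\cO(l),E[m])^\vee=\Hom(E,\cO(l-n-1)[n-m])=0\qquad\text{for }m\geq1.\]
The exceptional collection $\cO(k),\dots,\cO(k+n)$ is full, and $E$ is right orthogonal to its last $n$ members. Hence $E$ is a direct sum of shifts of $\cO(k)$. Each summand lies in $\cS_p$. If there is one, then $p(k)=0$, so $t_j=k$ for some $j$. By Lemma \ref{lem_line}, the only shift of phase $\frac12$ is then $\cO(k)[n-j]$.
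\end{proof}

\section{The equality $\fD^{\PP^n}=S(\fD^\iin)$}\label{sec_main}

We prove the main result in \S\ref{sec_proof}, and the optimality of its range in \S\ref{sec_sharp}.

\subsection{Proof of the main result}\label{sec_proof}

\begin{thm}\label{thm_main}
Take $A_\Hall$ with $n$ arbitrary, or $A_K$ with $n\leq3$, or $A_{u,v}$ with $n=2$. Then $S(\fD^\iin_\bullet)$ exists and equals $\fD^{\PP^n}_\bullet$. Its coefficients are the values of the polynomials $P_{p,\gamma}$.
\end{thm}

\begin{proof}
The diagram $\fD^{\PP^n}_\bullet$ is consistent by Theorem \ref{thm_consistency}. By Theorem \ref{thm_initial}, the only nonempty moduli stacks of nonzero class over $U^\iin$ are the $\fM_p(m\gamma_{k,j})$ with $p\in W_{k,j}$. Since $\cO(k)$ is exceptional, this stack is $BGL_m$, also as a derived stack. So $\fD^{\PP^n}_\bullet$ is a consistent completion of $\fD^\iin_\bullet$, and Proposition \ref{prop_unique} applies.
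\end{proof}

\subsection{Optimality of the range}\label{sec_sharp}

The following lemma gives the simplest of the relations forced by consistency when $n\geq3$.

\begin{lem}\label{lem_commute}
If an initial diagram has a consistent completion, then $e_{0,1}(1)$ commutes with $e_{1,j}(1)$ for $3\leq j\leq n$.
\end{lem}

\begin{proof}
Put $\alpha=\gamma_{0,1}$, $\beta=\gamma_{1,j}$ and $\gamma=\alpha+\beta$. Choose $p$ with $t_1=0$, $t_j=1$ and $t_n<2$. By \eqref{eq_minimal} and consistency, the coefficient of $\alpha$ is constant on $W_{0,1}$. This hypersurface meets $U^\iin$, so $g_p(\alpha)=e_{0,1}(1)$. In the same way, $g_p(\beta)=e_{1,j}(1)$.

The classes $\alpha$ and $\beta$ span a face of $\Gamma_p$ and are part of a basis of $\Gamma$. So they are the only classes $<_p\gamma$. Arbitrarily close to $p$, there are points $q\in\gamma^\perp$ with either sign of $\alpha(q)=-\beta(q)$. Let $s_1<\dots<s_n$ be the roots of $q$.

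If $\alpha(q)<0$, then $s_1>0$. All the roots of $q$ lie in $(0,2)$, so $q\in U^\iin$ and $g_q(\gamma)=0$. Consistency gives $g_p(\gamma)=g_p(\beta)g_p(\alpha)$.

If $\alpha(q)>0$, we use that $0<s_2<1$, which holds because $j\geq3$. We find
\[ \gamma(q_2)=\frac{\alpha(q)}{0-s_2}+\frac{\beta(q)}{1-s_2}=-\alpha(q)\Big(\frac1{s_2}+\frac1{1-s_2}\Big)<0.\]
So $\gamma\notin\Gamma_q$, and again $g_q(\gamma)=0$. Consistency now gives $g_p(\gamma)=g_p(\alpha)g_p(\beta)$.
\end{proof}

\begin{thm}\label{thm_sharp}
The diagram $\fD^\iin_{u,v}$ has no consistent completion if $n\geq3$. The diagram $\fD^\iin_K$ has no consistent completion if $n\geq4$.
\end{thm}

\begin{proof}
With $\alpha$ and $\beta$ as above, we have $\chi(\alpha,\beta)=(-1)^{j-1}(n+1)$ and $\chi(\beta,\alpha)=0$. For $j=3$, it follows that $z^\alpha$ and $z^\beta$ do not commute in $A_{u,v}$.

For $j=4$, apply \eqref{eq_word} with $F=1$. The number $(e_\beta e_\alpha)(1)$ is the constant term of $(1-y)^{-n-1}$ expanded at $y=0$, which is $1$. The number $(e_\alpha e_\beta)(1)$ is the constant term of the expansion at $y=\infty$, which is $0$. In both cases we conclude by Lemma \ref{lem_commute}.
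\end{proof}

In the proof of Lemma \ref{lem_commute}, the stack $\fM_q(\gamma)$ is empty on both sides of $p$. So the obstruction applies to any invariant which vanishes on empty moduli spaces, and it cannot be avoided by relaxing the support condition in Definition \ref{def_diagram}.

\section{Applications to $\PP^2$ and $\PP^3$}\label{sec_applications}

\subsection{Comparison with Bousseau's theorem}

Let $n=2$. The point $(x_0,y_0)$ of \cite{Bou22} corresponds to $p=x^2-2x_0x-2y_0$. Under this identification, his domain is $U$, the real part of his central charge is $-\frac12\gamma(p)$, and his regulator is $\varphi_p$. After adjoining $(uv)^{1/2}$, the basis $(-(uv)^{1/2})^{-\chi(\gamma,\gamma)}z^\gamma$ of $A_{u,v}$ satisfies the relations of his quantum torus. At a general point of a ray, Meinhardt's theorem \cite{Mei} expresses $\log g_p$ through intersection Hodge polynomials, as explained in \cite[\S3.4]{Bou22}. Hence our $\fD^{\PP^2}_{u,v}$ is his diagram.

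His completion satisfies our support condition. Indeed, if $\gamma(p)=0$, then
\[ \gamma(p_1)\gamma(p_2)=\gamma(x)^2-\gamma(1)\gamma(x^2).\]
This does not depend on $p$, and $\gamma(p_1)+\gamma(p_2)$ stays positive along his rays. So a ray whose class lies in $\Gamma_p$ at its initial point keeps this property. The class of a new ray is a sum of classes of incoming rays, so all rays have it. The third case of Theorem \ref{thm_main} is therefore \cite[Theorem 0.1]{Bou22}.

\subsection{$K$-theoretic Donaldson--Thomas invariants}

\begin{cor}\label{cor_DT}
Let $n\leq3$, $p\in U$ and $\gamma\neq0$. The scattering algorithm gives finitely many rational numbers $c_{\underline\alpha}$, indexed by sequences of classes $\pm[\cO(k)]$ with $t_1\leq k\leq t_n$ and with sum $\gamma$, such that
\[ \chi(\fM_p(\gamma),F)=\sum_{\underline\alpha}c_{\underline\alpha}\,I_{\underline\alpha}(F)\qquad\text{for all }F\in R.\]
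\end{cor}

\begin{proof}
If $\gamma\notin\Gamma_p$, the stack is empty. Otherwise, substitute \eqref{eq_weyl} in $P_{p,\gamma}$, and let $c_{\underline\alpha}$ be the coefficient of the word $e_{\alpha_1}\cdots e_{\alpha_l}$. The formula follows from Theorem \ref{thm_main} and \eqref{eq_word}.
\end{proof}

If there are no strictly semistable objects, then $\fM_p(\gamma)$ is a $\C^*$-gerbe over a proper algebraic space $M$. For $F$ of weight zero, the left-hand side is then $\chi(M,\cO^{\mathrm{vir}}_M\otimes F)$. The exterior powers of the virtual cotangent bundle are tautological, so the formula computes in particular the virtual $\chi_y$-genus.

For $n=3$, the $\sigma_f$ are, up to the action of $\widetilde{GL}{}^+_2(\R)$, the stability conditions obtained by double tilting in \cite{Mac14,BMS16}. Indeed, the two families lift the same central charges, and line bundles are semistable with the same phases in both. When the roots of $p$ lie in $(0,1)$, the two vanishing arguments in the proof of Theorem \ref{thm_initial} identify $\cP(\frac12,\frac32]$, for either family, with the heart defined by the tilting bundle $\cO(1)\oplus\dots\oplus\cO(4)$. So the families agree at one point, and hence everywhere.

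Moduli spaces of Gieseker stable sheaves and of PT stable objects are realized as moduli spaces for these stability conditions in \cite{JLMM}. For the comparison with Gieseker stability in higher dimension, see \cite{Xu}. We do not reprove these comparisons, and none of our theorems uses them.

\subsection{Two examples on $\PP^3$}

Let $\alpha=-[\cO(-1)]$ and $\beta=[\cO]$, so that $\gamma=\alpha+\beta$ is the class of the structure sheaf of a plane. Take $p$ with $-2<t_1$, $t_2=-1$ and $t_3=0$. On the side $\beta(q)>0$, the hyperplane $\gamma^\perp$ enters $U^\iin$, so $g_p(\gamma)=e_\beta e_\alpha$. On the other side, consistency gives
\[ g_q(\gamma)=e_\beta e_\alpha-e_\alpha e_\beta .\]
Put $y=z_\alpha/z_\beta$. On a class $F$ with value $y^{-m}$, this form takes the difference of the constant terms of $y^{-m}(1-y)^{-4}$ at $0$ and at $\infty$. The result is $(m+1)(m+2)(m+3)/6$, which is the Euler characteristic of $\cO(m)$ on the dual projective space.

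Now take $p$ with $t_1=0$ and $t_3=4$, and let $\gamma=[\cO]+[\cO(4)]$. The category $\cS_p$ contains the nonsplit extension of $\cO(4)$ by $\cO[2]$ given by $H^3(\cO(-4))=\C$. By Lemma \ref{lem_local}, this object is semistable at the nearby points of $\gamma^\perp$ where the extreme roots have moved towards each other. On the other side, the computation in the proof of Lemma \ref{lem_commute} gives $\gamma\notin\Gamma_q$, so there is no semistable object of class $\gamma$. Thus a wall of $\fD^{\PP^3}_\bullet$ can come to an end as the roots move apart, by leaving the region defined by \eqref{eq_cone_intro}.

\end{document}
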